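# Sharp Decay, Scattering and Asymptotics for the Defocusing Wave Equation in 1+1 Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal decay rate of the potential energy for real solutions to $\partial_t^2\phi-\partial_x^2\phi+|\phi|^{p-1}\phi=0$ whose initial energy has a finite first moment. For every $p>1$, the rate is
$$t^{-\frac{p-1}{p+3}}(\log t)^{-\frac{p+1}{p+3}}.$$
The upper bound improves on the weighted estimates of Wei and Yang by the logarithm. To show that it is attained, we construct an infinite-dimensional family of solutions that scatter to nonlinear oscillations modulated by an expanding relativistic fluid. For these solutions, this answers the question of Lindblad and Tao about the asymptotic states of the equation.

The upper bound follows from two explicit vector field multipliers. The construction uses the hodograph transform and a partial Borel summation of the geometric optics expansion.

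# Part I. Introduction and setup

Section 1 contains the background and the results. Section 2 explains the rate heuristically, and Sections 3 and 4 collect preliminaries.

## 1 Introduction

This paper concerns the late-time behaviour of real-valued solutions to
$$\partial_t^2\phi-\partial_x^2\phi+|\phi|^{p-1}\phi=0,\qquad (t,x)\in\mathbb R^{1+1},\quad p>1, \tag{1.1}$$
with finite weighted energy
$$\mathcal E[\phi]:=\int_{\mathbb R}(1+|x|)\,\mathbb T_{00}(0,x)\,dx,\qquad \mathbb T_{00}:=\tfrac12\phi_t^2+\tfrac12\phi_x^2+F,\qquad F:=\frac{|\phi|^{p+1}}{p+1}.$$
We begin with an informal statement.

**Theorem 1.1 (Main result, informal version).** *If $\mathcal E[\phi]<\infty$, then $\int|\phi(t,x)|^{p+1}dx$ is at most a constant times*
$$\Lambda(t):=t^{-\frac{p-1}{p+3}}(\log t)^{-\frac{p+1}{p+3}}.$$
*There is an infinite-dimensional family of such solutions, with explicit asymptotics, for which this integral is comparable to $\Lambda(t)$ at all large times.*

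### 1.1 Motivation and historical context

Free waves on the line do not decay, so (1.1) cannot be treated perturbatively at late times, however small the data. Lindblad and Tao [LT] proved that $\|\phi(t)\|_{L^\infty}$ tends to zero on average in time. They conjectured a polynomial rate and asked what solutions scatter to. They proposed nonlinear geometric optics as a possible approach, while expecting it to be very hard to justify.

Wei and Yang [WY] removed the time average, and proved $\|\phi(t)\|_{L^\infty}\lesssim t^{-(p-1)/((p+1)^2+4)}$ when $\mathcal E[\phi]<\infty$. Their multipliers bound the potential energy by $t^{-(p-1)/(p+3)}$. They remarked that their interior estimates could be improved, though apparently not by much. To our knowledge, the optimal rate was unknown, and so were the asymptotics of every nonzero finite energy solution.

Formally, slowly modulated oscillations of (1.1) obey Whitham's equations [W], which here are relativistic Euler equations. Their expanding solutions go back to Landau [L] and Khalatnikov [K], whose hodograph transform and Bessel representation we use. For complex fields, the relation to relativistic fluids is made rigorous in [SWZ1, BC, S].

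Real fields are harder because their oscillations are parametrically unstable, see [GKLS]. The closest earlier construction is that of Shao, Wei and Zhang [SWZ2]. Starting from the same leading-order ansatz as ours, they obtain real blow-up solutions from self-similar implosions in dimensions $d\ge4$, for large odd $p$. Our flows are not self-similar, our nonlinearity need not be smooth, and we handle the instability differently.

### 1.2 The main results

We write $u=(t-x)/2$ and $v=(t+x)/2$, so that (1.1) reads $\phi_{uv}+|\phi|^{p-1}\phi=0$.

**Theorem 1.2 (Decay).** *If $\mathcal E[\phi]<\infty$, then for $t\ge2$*
$$\int_{\mathbb R}\Big(\frac{|u|}{t}\phi_u^2+\frac{|v|}{t}\phi_v^2+|\phi|^{p+1}\Big)(t,x)\,dx\le C(p,\mathcal E[\phi])\,\Lambda(t).$$

To describe the scattering states, set
$$\kappa=\frac1{p-1},\qquad c=\sqrt{\frac{p-1}{p+3}},\qquad \omega_*=\operatorname{arcosh}\frac{p+1}2 .$$
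Then $\sinh\omega_*=\frac{p-1}{2c}=\frac{(p+3)c}2$ and $\tanh\frac{\omega_*}2=c$. Let $U$ be the solution to $U''+|U|^{p-1}U=0$ with $U(0)=U(\pi)=0$ and $U>0$ on $(0,\pi)$. It satisfies $U(\theta+\pi)=-U(\theta)$.

**Definition 1.3.** A *scattering datum* is an entire function $f$, real on $\mathbb R$, such that for some $\omega_0>\omega_*$ and every $R>0$
$$f(Y)\gtrsim e^{-|Y|\sinh\omega_0},\qquad |f(Y+Y')|\lesssim_R e^{-|Y|\sinh\omega_0}\qquad(Y\in\mathbb R,\ Y'\in\mathbb C,\ |Y'|\le R).$$
With $I_0$ the modified Bessel function, we associate to $f$ the following functions of $\zeta=(T,Y)$:
$$\chi=\frac{e^T}2\int_{-T}^TI_0\big(\sqrt{T^2-y^2}\big)f(Y-y)\,dy,\qquad A=e^{-T},\quad a=e^{-\frac{p-1}2(T-Y/c)},\quad b=e^{-\frac{p-1}2(T+Y/c)}.$$
Regarding $\chi$ as a function of $(a,b)$, we then put
$$u=-\partial_a\chi,\qquad v=-\partial_b\chi,\qquad S=\chi+au+bv. \tag{1.2}$$

For example, the convolution of $e^{-Y^2}$ with any function comparable to $e^{-|Y|\sinh\omega_0}$ is a scattering datum.

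**Theorem 1.4 (Scattering).** *Let $f$ be a scattering datum. For suitable $T_0,S_0$, the map $\zeta\mapsto(u,v)$ is a diffeomorphism from $\{T>T_0,\ S\ge S_0\}$ onto the future $\Omega$ of a spacelike curve asymptotic to the cone $t=|x|$. There is a global solution $\phi$ to (1.1) with $\mathcal E[\phi]<\infty$ such that, throughout $\Omega$,*
$$\phi=A\big(U(S)+O(S^{-1})\big),\quad \phi_u=Aa\big(U'(S)+O(S^{-1})\big),\quad \phi_v=Ab\big(U'(S)+O(S^{-1})\big). \tag{1.3}$$
*Moreover, there is $\epsilon>0$ such that, for large $t$,*
$$\sup_{x:\,(t,x)\notin\Omega}|\phi(t,x)|^{p+1}\lesssim t^{-1-\epsilon},\qquad \int_{x:\,(t,x)\notin\Omega}\mathbb T_{00}(t,x)\,dx\lesssim t^{-\epsilon}. \tag{1.4}$$

**Theorem 1.5 (Asymptotics and optimality).** *Distinct scattering data give distinct solutions. Each of these satisfies, for all large $t$,*
$$\int_{\mathbb R}|\phi(t,x)|^{p+1}dx\asymp\Lambda(t),\qquad \|\phi(t)\|_{L^\infty}\asymp\big(t\sqrt{\log t}\big)^{-\frac1{p+1}}.$$

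**Remark 1.6 (Small data).** The rescaled solutions $\lambda^{2\kappa}\phi(\lambda t,\lambda x)$ have $\mathcal E\to0$ as $\lambda\to0$. Thus $\Lambda(t)$ is optimal for small data too.

**Remark 1.7 (What is not claimed).** We do not prove that every solution has the form (1.3), nor that the data of our solutions can be taken compactly supported. We also do not determine the optimal $L^\infty$ rate over the whole class $\mathcal E<\infty$.

### 1.3 A sketch of the proof and the structure of the paper

***Step 1): Energy estimates (Section 5).*** We deform a multiplier of [WY] by factors that vary slowly in $\log u$ and $\log v$. One deformation gains $(\log t)^{-c^2/2}$ up to time $\sqrt t$. A second gains $(\log t)^{-1/2}$ between times $\sqrt t$ and $t$.

***Step 2): The fluid (Section 6).*** The phase $S$ solves the Euler equations. As $T\to\infty$, it is almost self-similar on complex balls in $\zeta$ of arbitrarily large radius.

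***Step 3): The expansion (Section 7).*** We correct $AU(S)$ by a series in $1/S$. The large radius from Step 2 lets us continue its Borel transform along any prescribed interval $[0,Z]$. This gives an approximate solution with error $e^{-ZS}$.

***Step 4): The exact solution (Sections 8 and 9).*** The instability amplifies errors by at most $e^{CS}$, where $C$ depends only on $p$. For large $Z$, the remainder can therefore be found by integrating from infinity. The rates are then read off from $\chi$.

## 2 A model computation

This section is heuristic and is not used in the proofs.

The simplest modulated oscillations are boost invariant. They have amplitude $A\asymp(t^2-x^2)^{-1/(p+3)}$ and correspond to $\chi=e^{2T}$, the flow of Hwa and Bjorken [H, Bj]. Their potential energy in $|x|\le t/2$ is of size $t^{-c^2}$, but their total energy is infinite.

In general, $n=e^{-2T}\chi$ measures the wave action per unit rapidity, and it solves the telegraph equation $n_{TT}+2n_T=n_{YY}$. Finite energy forces $n$ to be localised in $Y$. It then spreads diffusively, so $n\asymp T^{-1/2}$ near $Y=0$. Since (1.2) gives $tA^{(p+3)/2}\asymp n$ there, we expect $A\asymp(t\sqrt{\log t})^{-2/(p+3)}$, that is, $tA^{p+1}\asymp\Lambda(t)$.

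## 3 Notation and preliminaries

We write $g\lesssim h$ for $g\le Ch$, and $g\asymp h$ if also $h\lesssim g$. For a vector field $X=X^u\partial_u+X^v\partial_v$ and a nowhere timelike curve $\Gamma$, define the flux
$$\mathcal F_X[\Gamma]=\int_\Gamma(X^u\phi_u^2+2X^vF)\,|du|+(X^v\phi_v^2+2X^uF)\,|dv|.$$
Solutions satisfy $\partial_v(\phi_u^2)+2\partial_uF=0=\partial_u(\phi_v^2)+2\partial_vF$. Hence the flux through the future boundary of a region, minus that through its past boundary, is the integral over the region of
$$\mathcal B_X=(\partial_vX^u)\phi_u^2+(\partial_uX^v)\phi_v^2+2(\partial_uX^u+\partial_vX^v)F. \tag{3.1}$$
On a segment with endpoints $P,P'$ and tangential derivative $\partial$, Cauchy–Schwarz gives
$$|\phi(P)|^{\frac{p+3}2}\le|\phi(P')|^{\frac{p+3}2}+\tfrac{p+3}2\Big(\int(\partial\phi)^2\int|\phi|^{p+1}\Big)^{1/2}. \tag{3.2}$$

As in [WY], finite energy means $\int\mathbb T_{00}\,dx<\infty$. We use the standard Cauchy theory, which follows from d'Alembert's formula, (3.1) and (3.2). Finite energy data, posed on $\{t=0\}$ or on a uniformly spacelike Lipschitz graph over it, have a unique global solution. This solution obeys finite speed of propagation and the flux identities. Its $L^\infty$ and $C^{1/2}$ norms are bounded in terms of the energy, cf. [LT].

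## 4 An ODE lemma

Let $L=\partial_\theta^2+p|U|^{p-1}$, and define the complex Banach spaces
$$\mathcal X=\{\xi\in C^2[0,\pi]:\xi(0)+\xi(\pi)=0=\xi'(0)+\xi'(\pi)\},\qquad \mathcal X_0=\{w\in\mathcal X:w(0)=0\}.$$
We have $\mathcal X=\mathcal X_0\oplus\mathbb CU'$, and $\|w/U\|_\infty\lesssim\|w\|_{\mathcal X}$ for $w\in\mathcal X_0$. Note also that $U\in\mathcal X_0$ and $L(\kappa U)=-U''$.

**Lemma 4.1.**

*a) The map $(\eta,\rho)\mapsto g=L\eta+\rho U'$ is an isomorphism $\mathcal X_0\times\mathbb C\to C[0,\pi]$, and $\rho=\int gU'/\int U'^2$. In particular, there is $w_0\in\mathcal X_0$ with $Lw_0=-U$.*

*b) For real $z\ne0$, the operator $L_z=L-2z\partial_\theta+z^2$ is an isomorphism $\mathcal X\to C[0,\pi]$.*

*Proof.* The kernel of $L$ is spanned by $U'$ and $\theta U'+2\kappa U$. The latter vanishes at $0$ but not at $\pi$, so the Dirichlet problem for $L$ is uniquely solvable. If $\eta(0)=\eta(\pi)=0$, then $\int_0^\pi U'L\eta=-U'(0)(\eta'(0)+\eta'(\pi))$. This proves a).

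For b), it suffices to prove injectivity. If $L_z\xi=0$, extend $\xi$ antiperiodically. Then $e^{-z\theta}\xi$ lies in the kernel of $L$ on $\mathbb R$, so it grows at most linearly in both directions. Hence $\xi=0$. ∎

# Part II. Energy estimates

This part proves Theorem 1.2 and is independent of Part III.

## 5 Multipliers with logarithmic weights

In this section, implicit constants depend only on $p$ and $\mathcal E[\phi]$.

In $\{x\ge t\ge0\}$, the fields $\partial_u+\partial_v$ and $-u\partial_u+v\partial_v$ have nonnegative components and $\mathcal B_X=0$. Therefore
$$\int_{x\ge t}\big(|u|\phi_u^2+v\phi_v^2+xF\big)\,dx\lesssim1,\qquad \int_0^\infty\big((1+v)\phi_v^2+F\big)\big|_{u=0}\,dv\lesssim1, \tag{5.1}$$
and symmetrically for $x\le-t$. This proves Theorem 1.2 in $|x|\ge t$.

For the rest of the section, we *shift $u$ and $v$ by one*, so that $\{|x|\le t\}=[1,\infty)^2$. We put
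$$\tau=\tfrac12\log(uv),\qquad y=\tfrac12\log(v/u),\qquad \nu=\frac2{p+3},\qquad \mu_+=1,\quad\mu_-=c^2=1-2\nu.$$

### 5.1 The multipliers

Fix a sign $\pm$, write $\mu=\mu_\pm$, and let $\sigma=\sigma(\tau)$ be affine with slope $\pm2\mu$. Given constants $K,B$, set
$$H(\sigma,y)=\frac{\sqrt{\sigma^2+K^2y^2}-\sigma}{K^2},\qquad g=\pm\Big(\frac{c^2}{2\mu}\log\sigma+\frac B\sigma+2\nu H\Big),\qquad r=-H_y,$$
$$X_\pm=(uv)^{-\nu}e^g\big(e^ru\partial_u+e^{-r}v\partial_v\big).$$
Replacing $g$ and $r$ by zero gives the field $X_0$ of [WY]. Note that $0\le H\le|y|/K$ and $|r|\le1/K$.

**Proposition 5.1.** *There are $K\ge4$ and $\sigma_0\ge B\ge1$, depending only on $p$, such that in $[1,\infty)^2\cap\{\sigma\ge\sigma_0\}$*
$$\mathcal B_{X_\pm}\le-\varpi\,\partial_u\partial_v(\phi^2),\qquad\text{where}\quad|(u\partial_u)^i(v\partial_v)^j\varpi|\lesssim(uv)^{-\nu}e^g\quad(i,j\le1).$$

*Proof.* *Step 1): Reduction to a differential inequality.* Write $X=X_\pm$ and $h=H_y$. We compute
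$$H_\sigma=\frac{\sqrt{1-K^2h^2}-1}{K^2}\in\Big[-h^2,\,-\frac{h^2}2-\frac{K^2h^4}8\Big],\qquad h_y=\frac{(1-K^2h^2)^{3/2}}\sigma,\qquad|h_\sigma|\le\frac{|h|}\sigma,$$
$$g_\tau=\frac{c^2}\sigma-\frac{2\mu B}{\sigma^2}+4\mu\nu H_\sigma,\qquad g_y=\pm2\nu h. \tag{5.2}$$
Since $\sigma\ge B$, we have, with constants independent of $K$ and $B$,
$$|g_\tau|+|r_y|\lesssim\sigma^{-1}+h^2,\qquad|r|+|g_y|\lesssim|h|,\qquad|r_\tau|\lesssim|h|/\sigma. \tag{5.3}$$
These quantities are small if $K$ and $\sigma_0$ are large. Then $\partial_vX^u$ and $\partial_uX^v$ are negative, and we define
$$\varpi:=\sqrt{\partial_vX^u\,\partial_uX^v}=\tfrac12(uv)^{-\nu}e^g\sqrt{(2\nu-g_\tau-r_y)^2-(g_y+r_\tau)^2}.$$
The bounds on $\varpi$ hold because all derivatives of $g$ and $r$ of positive order are bounded.

The first two terms in (3.1) are at most $-2\varpi\phi_u\phi_v$, and $2\phi_u\phi_v=\partial_u\partial_v(\phi^2)+2(p+1)F$. Hence
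$$\mathcal B_X\le-\varpi\,\partial_u\partial_v(\phi^2)+2(uv)^{-\nu}e^gF\,\mathcal H,$$
where
$$\mathcal H=(2-2\nu+g_\tau-r_y)\cosh r-(g_y-r_\tau)\sinh r-\tfrac{p+1}2\sqrt{(2\nu-g_\tau-r_y)^2-(g_y+r_\tau)^2}.$$

*Step 2): Proof that $\mathcal H\le0$.* The expression $\mathcal H$ is even in the triple $(r,g_y,r_\tau)$. It vanishes at the origin since $2-2\nu=(p+1)\nu$. Taylor's theorem and (5.3) give
$$\mathcal H\le\frac{g_\tau}\nu+\frac{p-1}2r_y+(1-\nu)r^2-rg_y+\frac{p+1}{8\nu}g_y^2+C_0(\sigma^{-2}+h^4),$$
with $C_0=C_0(p)$. The three quadratic terms sum to $2(1-\nu\pm\nu)h^2=2\mu h^2$. Now insert (5.2), and use $c^2/\nu=(p-1)/2$ and $\sigma h_y\ge1-\frac32K^2h^2$. The terms of order $\sigma^{-1}$ and $h^2$ cancel, leaving
$$\mathcal H\le\frac{3(p-1)K^2}4\frac{h^2}\sigma-\Big(\frac{\mu K^2}2-C_0\Big)h^4-\Big(\frac{2\mu B}\nu-C_0\Big)\frac1{\sigma^2}.$$
This is nonpositive if we choose first $K$ and then $B$ large. ∎

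### 5.2 Proof of Theorem 1.2

Let $\Gamma_\ell$ be the future boundary of the square $[1,\ell]^2$. In both applications of Proposition 5.1 below, $e^g\lesssim(uv)^{\nu/2}$. Since $\phi$ is bounded, integrating by parts in $u$ and $v$ gives
$$\Big|\int_{u_1}^{u_2}\!\!\int_{v_1}^{v_2}\varpi\,\partial_u\partial_v(\phi^2)\,dv\,du\Big|\lesssim(u_1v_1)^{-\nu/2}. \tag{5.4}$$
By (5.1), the flux of $X_\pm$ through the part of $\{u=1\}\cup\{v=1\}$ where $uv\ge V$ is $O(V^{-\nu/2})$.

*Step 1).* Apply $X_+$ in $[1,\ell]^2$ with $\sigma=\sigma_0+2\tau$. This gives $\mathcal F_{X_+}[\Gamma_\ell]\lesssim1$. Since $\sigma\ge\log\ell$ on $\Gamma_\ell$,
$$\mathcal F_{X_0}[\Gamma_\ell]\lesssim(\log\ell)^{-c^2/2}. \tag{5.5}$$

*Step 2).* Apply $X_-$ between $\Gamma_{\sqrt\ell}$ and $\Gamma_\ell$, with $\sigma=\sigma_0+2c^2(\log\ell-\tau)$. This region consists of two rectangles with $u_1v_1\ge\sqrt\ell$. On $\Gamma_{\sqrt\ell}$ we have $e^g\lesssim(\log\ell)^{-1/2}$. Thus (5.4) and (5.5) give
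$$\mathcal F_{X_-}[\Gamma_\ell]\lesssim(\log\ell)^{-(1+c^2)/2}+\ell^{-\nu/4}.$$
On $\Gamma_\ell$ we have $\log\ell-\tau=|y|$, so
$$(uv)^{-\nu}e^g\gtrsim\ell^{-2\nu}e^{2\nu|y|}(1+|y|)^{-1/2}e^{-\nu|y|/2}\gtrsim\ell^{-2\nu}.$$
Consequently, the flux of $u\partial_u+v\partial_v$ through $\Gamma_\ell$ is at most a constant times $\ell^{2\nu}(\log\ell)^{-(1+c^2)/2}=\ell\Lambda(\ell)$.

*Step 3).* For this last field, $\mathcal B_X=4F\ge0$. Its flux through $\{t\}\times[-t,t]$ is therefore at most its flux through $\Gamma_{1+t}$. Together with (5.1), this proves the theorem. ∎

# Part III. Scattering and explicit asymptotics

We fix a scattering datum $f$ and prove Theorems 1.4 and 1.5. The large parameters below are chosen in the order $Z$, $R$, $T_0$, $S_0$.

## 6 The background fluid

### 6.1 Asymptotics of the potential

For real $\zeta$ with $T>0$, let $\tanh\omega$ be the point of $[-\tanh\omega_0,\tanh\omega_0]$ closest to $Y/T$. Set $\mathbf m=(1+\cosh\omega,-\sinh\omega)$.

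**Lemma 6.1.**

*a) The function $\chi$ is entire. For every $R$, we have $\chi(\zeta+\zeta')/\chi(\zeta)-e^{\mathbf m\cdot\zeta'}\to0$ as $T\to\infty$, uniformly in $Y\in\mathbb R$ and in $\zeta'\in\mathbb C^2$ with $|\zeta'|\le R$.*

*b) If $|\omega'|\le\omega_0$, then $\chi\lesssim Te^{T(1+\cosh\omega')-Y\sinh\omega'}$. If $|Y|\le T\tanh\omega_0$ and $T$ is large, then $\chi\ge e^T$.*

*c) If $\omega_1<\omega_0$, then, uniformly in $|Y|\le T\tanh\omega_1$ as $T\to\infty$,*
$$\chi=\frac{e^{T+\sqrt{T^2-Y^2}}}{\sqrt{8\pi}\,(T^2-Y^2)^{1/4}}\Big(\int_{\mathbb R}f(y)e^{y\sinh\omega}dy+o(1)\Big).$$

*Proof.* *a)* Write $\chi=\frac12Te^T\int_{-1}^1I_0(T\sqrt{1-\lambda^2})f(Y-T\lambda)\,d\lambda$, which is entire. We have $|I_0(x+z)|\le e^{|z|}I_0(x)$ for real $x$, and $|f(Y+Y')|\lesssim_Rf(Y)$. Hence $|\chi(\zeta+\zeta')|\lesssim_R\chi(\zeta)$ for $T\ge1$. By Montel's theorem and the identity theorem, it suffices to treat fixed real $\zeta'$.

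Let $\Pi(T,y)=I_0(\sqrt{T^2-y^2})\mathbf 1_{|y|<T}$. Then
$$2e^{-T-T'}\chi(\zeta+\zeta')=\int\Pi(T+T',y+Y')f(Y-y)\,dy.$$
The integrand is supported in $|y|\le T+O(1)$. It is at most $\exp(T\Psi(y/T)+O(\sqrt T))$, where
$$\Psi(\lambda)=\sqrt{(1-\lambda^2)_+}-|Y/T-\lambda|\sinh\omega_0.$$
On $[-1,1]$, the function $\Psi$ is maximal at $\lambda_*=\tanh\omega$, and $\Psi(\lambda)\le\Psi(\lambda_*)-\frac12(\lambda-\lambda_*)^2$. On the other hand, the range $|y-T\lambda_*|\le1$ shows that
$$e^{-T}\chi(\zeta)\ge\exp\big(T\Psi(\lambda_*)-O(\log T)\big). \tag{6.1}$$
So the range $|y-T\lambda_*|>T^{4/5}$ contributes $o(e^{-T}\chi(\zeta))$. In the remaining range, $I_0(x)\sim e^x/\sqrt{2\pi x}$ gives
$$\Pi(T+T',y+Y')/\Pi(T,y)=e^{T'\cosh\omega-Y'\sinh\omega}+o(1).$$
This proves a).

*b)* For the first claim, use $I_0(x)\le e^x$, $\sqrt{T^2-y^2}\le T\cosh\omega'-y\sinh\omega'$ and $f(Y-y)\lesssim e^{-(Y-y)\sinh\omega'}$. The second follows from (6.1).

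*c)* For fixed $y$, we have $\Pi(T,Y-y)/\Pi(T,Y)=e^{y\sinh\omega}+o(1)$. By concavity of $\sqrt{T^2-y^2}$, this ratio is $O((1+|y|)^{1/2}e^{y\sinh\omega})$ for all $y$. Dominated convergence applies. ∎

Let $\mathbb H=\{T\ge T_0\}\subset\mathbb R^2$, and let $\mathcal D_R$ be its open $R$-neighbourhood in $\mathbb C^2$. We have $ab=A^{p-1}$ and
$$a\partial_a=-\kappa(\partial_T-c\partial_Y),\qquad b\partial_b=-\kappa(\partial_T+c\partial_Y). \tag{6.2}$$
Define
$$m_{1,2}=\kappa(1+\cosh\omega\pm c\sinh\omega)\ge\kappa,\qquad G=\begin{pmatrix}a^2\chi_{aa}&ab\chi_{ab}\\ab\chi_{ab}&b^2\chi_{bb}\end{pmatrix}.$$
By Cauchy's estimates, Lemma 6.1a) may be differentiated. On $\mathcal D_R$, with $\omega$ evaluated at the nearest point of $\mathbb H$, we obtain $G=O(|\chi|)$ and
$$\frac{au}\chi=m_1+o(1),\qquad\frac{bv}\chi=m_2+o(1),\qquad\frac{\det G}{\chi^2}=m_1m_2(1+m_1+m_2)+o(1), \tag{6.3}$$
$$\nabla\log S,\ \ \nabla\log(au),\ \ \nabla\log(bv)=\mathbf m+o(1). \tag{6.4}$$
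Here $o(1)$ refers to $\operatorname{Re}T\to\infty$ at fixed $R$.

### 6.2 The region covered by the fluid

**Lemma 6.2.** *Let $T_0$, and then $S_0$, be sufficiently large. The map $\zeta\mapsto(u,v)$ is a diffeomorphism from $\{T>T_0\}$ onto its image, and $dS=a\,du+b\,dv$. The level set $\Sigma=\{S=S_0\}$ is a graph $T=T_\Sigma(Y)$, $Y\in\mathbb R$, with*
$$T_\Sigma'(Y)\to\pm\tanh(\omega_0/2)\qquad\text{as }Y\to\pm\infty. \tag{6.5}$$
*Its image is a spacelike curve from $(u,v)=(\infty,0)$ to $(0,\infty)$. The image $\Omega$ of $\{S\ge S_0\}$ is the future of this curve.*

*Proof.* By (6.3), $u,v>0$ and the map is a local diffeomorphism. The formula for $dS$ follows from (1.2).

By (6.4), $\nabla\log(v/u)=(0,\frac{p-1}c)+o(1)$, while $\nabla\log u$ is bounded and $\partial_T\log u\ge1$. If two distinct points have the same $v/u$, the segment between them is therefore almost parallel to the $T$-axis, and $u$ is strictly monotone along it. So the map is injective.

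We have $\partial_T\log S\ge1$, and $S$ is bounded on $T_0\le T\le T_0+1$ by Lemma 6.1b). Hence $\Sigma$ is a graph. The same lemma shows that $T_\Sigma\to\infty$ as $Y\to\pm\infty$, and that eventually $\omega=\pm\omega_0$ on $\Sigma$. Now (6.4) gives (6.5).

On $\Sigma$ we have $a\,du+b\,dv=0$, $u\asymp1/a$ and $v\asymp1/b$. With (6.5), this gives the description of its image. Finally, $u\partial_u$ and $v\partial_v$ are bounded vector fields in $\zeta$ along which $S$ increases. Their forward flows are thus complete in $\{S\ge S_0\}$, so $\Omega$ contains the future of $\Sigma$. It contains no point strictly to the past of $\Sigma$, again because $S$ increases along these flows. ∎

### 6.3 The fluid equation and its linearisation

Define
$$E_1=a^{-1}\partial_u,\qquad E_2=b^{-1}\partial_v,\qquad E=E_1+E_2,\qquad D_j=SE_j,$$
$$\mathcal C\psi=\frac{\partial_u(A^2\psi_v)+\partial_v(A^2\psi_u)}{2A^{p+1}},\qquad q=A^{-p}A_{uv},\qquad\mathcal P=\kappa E^2+\mathcal C,\qquad Q=\partial_T^2-2\partial_T-\partial_Y^2.$$
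Then $E_jS=1$, and
$$\partial_u\partial_v(A\psi)=A^p(\mathcal C+q)\psi,\qquad\mathcal C=E_1E_2+S^{-1}(k_1E_1+k_2E_2),\qquad q=S^{-2}k_0, \tag{6.6}$$
where $k_1=D_2\log A$, $k_2=D_1\log(Ab)$ and $k_0=-S^2A\,\mathcal C(A^{-1})$.

**Lemma 6.3.**

*a) We have $\mathcal CS=0$ and $\mathcal P=\gamma S^{-2}Q$, where $\gamma=\kappa^2S^2/\det G$.*

*b) There is $C_*=C_*(p,\omega_0)$ such that the following holds for every $R$, once $T_0$ is large depending on $R$ and $f$. The coefficients of $D_1,D_2$ in $\zeta$ and the functions $k_0,k_1,k_2,\gamma^{-1}$ are holomorphic on $\mathcal D_R$. They and their first derivatives are bounded there by $C_*$. Moreover,*
$$|S(\zeta+(\tau,y))|\ge e^\tau|S(\zeta)|>0\qquad(\zeta\in\mathcal D_R,\ (\tau,y)\in\mathbb R^2,\ |y|\le\tau). \tag{6.7}$$

*Proof.* *a)* The function $e^{-T}\chi$ is the Riemann solution of $(\partial_T^2-\partial_Y^2-1)\psi=0$ with data $(0,f)$. Thus $Q\chi=0$. By (6.2),
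$$a^2\partial_a^2-(p+1)ab\,\partial_a\partial_b+b^2\partial_b^2=-\kappa Q. \tag{6.8}$$
Let $M$ be the symmetric $2\times2$ matrix with diagonal entries $1$ and off-diagonal entries $(p+1)/2$. Then $Q\chi=0$ says that $\operatorname{tr}(MG^{-1})=0$.

By (1.2), the Hessian of $S$ in $(u,v)$ is minus the inverse of the Hessian of $\chi$ in $(a,b)$. Hence $(E_1,E_2)^\top=-G^{-1}(a\partial_a,b\partial_b)^\top$. Using $A^2=(S_uS_v)^{2\kappa}$, we find
$$\mathcal CS=\kappa\Big(\frac{S_{uu}}{a^2}+(p+1)\frac{S_{uv}}{ab}+\frac{S_{vv}}{b^2}\Big)=-\kappa\operatorname{tr}(MG^{-1})=0.$$

Thus $S$ solves the translation invariant equation $\partial_u(A^2S_v)+\partial_v(A^2S_u)=0$. Under a variation $s$ of $S$, the variation of $A^2$ is $2\kappa A^2Es$, so the linearised operator is $2A^{p+1}\mathcal P$. Therefore $\mathcal P$ annihilates $1$, $a=S_u$ and $b=S_v$. So does (6.8).

In the frame $(a\partial_a,b\partial_b)$, the principal part of $\mathcal P$ has matrix $\kappa G^{-1}MG^{-1}$. By Cayley–Hamilton for the trace-free matrix $MG^{-1}$, this equals $-\kappa\operatorname{adj}M/\det G$. So $\mathcal P-\kappa^2Q/\det G$ is of first order and annihilates $1,a,b$. Hence it vanishes.

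*b)* The bounds follow from (6.3) on $\mathcal D_{R+1}$, the formula for $E_j$ and Cauchy's estimates. The limiting values in (6.3) do not depend on $R$. Finally, (6.7) follows from (6.4), because $\mathbf m\cdot(\tau,y)\ge(1+e^{-\omega_0})\tau$. ∎

## 7 Approximate solutions with exponentially small error

### 7.1 The profile equation

We introduce an independent variable $N$, which will eventually be set equal to $S$. On functions of $(N,\zeta)$, we let $E_j$ act as $\partial_N+N^{-1}D_j$. We let $\mathcal C$ and $q$ act as in (6.6) with $S$ replaced by $N$, and keep $\mathcal P=\kappa E^2+\mathcal C$. Upon restriction to $N=S(\zeta)$, these operators agree with the original ones.

Our unknown is a function $\xi(N,\zeta)\in\mathcal X$, decomposed as $\xi=w+sU'$ with $w\in\mathcal X_0$. We extend $W=U+w$ antiperiodically in $\theta$ and set
$$\phi_{\rm app}=A\,W\big|_{\theta=S+s,\ N=S}. \tag{7.1}$$
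The phase shift $s$ keeps the zeros of $W$ at $\pi\mathbb Z$. On $[0,\pi]$, the nonlinearity is then the analytic function $U^p(1+w/U)^p$ of small $w$, for every real $p>1$.

By (6.6), $\mathcal CS=0$ and the chain rule, inserting (7.1) into (1.1) gives $A^p\mathcal R$, where
$$\mathcal R=(1+E_1s)(1+E_2s)W''+(1+E_1s)E_2W'+(1+E_2s)E_1W'+(\mathcal Cs)W'+(\mathcal C+q)W+|W|^{p-1}W.$$
This is antiperiodic, so we consider it on $[0,\pi]$. Since $LU'=0$,
$$\mathcal R=(L+E\partial_\theta+\mathcal C)\xi+qU+\mathcal N, \tag{7.2}$$
$$\mathcal N=qw+(Es)w''+(E_1s)(E_2s)W''+(E_1s)E_2w'+(E_2s)E_1w'+(\mathcal Cs)w'+U^p\sum_{j\ge2}\binom pj\Big(\frac wU\Big)^j.$$

**Proposition 7.1.** *For every $Z>0$, there are $T_0$ and a smooth real function $\xi:(0,\infty)\times\mathbb H\to\mathcal X$ such that, uniformly on $\mathbb H$ for large $N$,*
$$\|\xi\|_{\mathcal X}\lesssim N^{-1},\qquad\|E_j\xi\|_{\mathcal X}\lesssim N^{-2},\qquad\|\mathcal R\|_{C[0,\pi]}\lesssim e^{-ZN}.$$

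The proof occupies the rest of this section. It uses three classical tools: Nagumo's norms [N], Ovsyannikov's iteration [O], and the stepwise continuation of convolution equations from Borel summation, see [Br, Co].

We take $R\ge2$ and $T_0$ as in Lemma 6.3b). **In Sections 7.2 and 7.3, all constants are independent of $R$.** All constructions preserve reality for real $\zeta$.

### 7.2 The formal solution

**Lemma 7.2.** *There are $\delta,C>0$ and a formal solution $\xi=\sum_{n\ge1}\xi_n(\zeta)N^{-n}$ of $\mathcal R=0$, with holomorphic coefficients satisfying $\|\xi_n\|_{\mathcal X}\le C\,n!\,\delta^{-n}$ on $\mathcal D_{R-1}$.*

*Proof.* *Step 1): Norms.* Let $d(\zeta)=\min\{1,R-\operatorname{dist}(\zeta,\mathbb H)\}$. For holomorphic $g$ on $\mathcal D_R$, with values in $\mathbb C$, $\mathcal X$ or $C[0,\pi]$, set $|g|_k=\sup d^k\|g\|$. Cauchy's estimate on discs of radius $d/(k+1)$ gives $|\partial g|_{k+1}\le e(k+1)|g|_k$.

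For $0<\delta\le1$, let $\mathcal G_m$ be the space of series $g=\sum_{n\ge m}g_nN^{-n}$ with
$$\|g\|_m=\sum_{n\ge m}\frac{\delta^{n-m}}{n!}|g_n|_{3n-2m}<\infty.$$
Since $E_j(g_nN^{-n})=(D_j-n)g_nN^{-n-1}$, we have, uniformly in $\delta$,
$$\|E_jg\|_{m+1}+\|N^{-1}g\|_{m+1}\lesssim\|g\|_m,\qquad\|g\tilde g\|_{m+m'}\lesssim\|g\|_m\|\tilde g\|_{m'},\qquad\|g\|_m\le\delta\|g\|_{m+1}. \tag{7.3}$$

*Step 2): Inverting $\mathcal P$.* By Lemma 6.3a), $\mathcal P(s_nN^{-n})=N^{-n-2}\gamma S^nQ(S^{-n}s_n)$. We invert $Q$ from the future by
$$Q^{-1}g(\zeta)=\frac12\int_0^\infty\!\!\int_{-\tau}^\tau e^{-\tau}I_0\big(\sqrt{\tau^2-y^2}\big)\,g(\zeta+(\tau,y))\,dy\,d\tau.$$
The translations here preserve $\mathcal D_R$ and do not decrease $d$. We also have $\frac12\int_{-\tau}^\tau I_0(\sqrt{\tau^2-y^2})\,dy=\sinh\tau$. Given $\rho=\sum_{n\ge3}\rho_nN^{-n}$, it follows from (6.7) that $\mathcal Ps=\rho$ has the solution
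$$s_n=S^nQ^{-1}(S^{-n}\gamma^{-1}\rho_{n+2}),\qquad|s_n|_k\le\frac{C_*}{n(n+2)}|\rho_{n+2}|_k\qquad(n\ge1,\ k\ge0).$$
Together with Lemma 4.1a), this defines a linear map $g\mapsto(\eta,s)[g]$ solving $L\eta+(\mathcal Ps)U'=g$, with $\eta$ taking values in $\mathcal X_0$. Since $3(n+2)-8=3n-2$,
$$\|\eta\|_3+\|s\|_1\lesssim\delta\|g\|_4\qquad\text{for }g\in\mathcal G_4. \tag{7.4}$$

*Step 3): The fixed point.* Substitute $w=\kappa(Es)U+qw_0+\eta$ in (7.2). The terms $(Es)U''$ and $qU$ cancel, and
$$\mathcal R=L\eta+(\mathcal Ps)U'+(Eq)w_0'+\mathcal N_4(\eta,s),\qquad\mathcal N_4:=E\eta'+\mathcal Cw+\mathcal N.$$
The map $(\eta,s)\mapsto w$ is affine and bounded from $\mathcal G_3\times\mathcal G_1$ to $\mathcal G_2$. By (7.3), on each fixed ball of $\mathcal G_3\times\mathcal G_1$, the map $\mathcal N_4$ is bounded and Lipschitz into $\mathcal G_4$, uniformly for small $\delta$. For the binomial series, this uses $\|(w/U)^j\|_4\le\delta^{2j-4}(C\|w\|_2)^j$.

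The series $g_0=-(Eq)w_0'$ consists of one bounded term of order $N^{-3}$. So the norm of $(\eta,s)[g_0]$ in $\mathcal G_3\times\mathcal G_1$ is bounded independently of $\delta$. By (7.4), for small $\delta$ the map
$$g\mapsto-\mathcal N_4\big((\eta,s)[g_0+g]\big)$$
is a contraction on a ball of $\mathcal G_4$. Its fixed point gives $\mathcal R=0$ with $\xi\in\mathcal G_1$. Since $d=1$ on $\mathcal D_{R-1}$, the lemma follows. ∎

### 7.3 Continuation of the Borel transform

The Borel transform sends $N^{-n}$ to $z^{n-1}/(n-1)!$. It turns $\partial_N$ into $-z$, the factor $N^{-1}$ into $\mathcal I=\int_0^z$, and products into convolutions. In particular, $E_j$ becomes $-z+\mathcal ID_j$. These replacements turn (7.2) into
$$\hat{\mathcal R}(\hat\xi)=L_z\hat\xi+zk_0U+\mathcal V(\hat\xi).$$
We need two features of $\mathcal V$, both visible in (7.2):

* In each term, every occurrence of $\hat\xi$ lies under an integration $\mathcal I$ or in a convolution.
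* At most two derivatives $D_j$ act on any occurrence of $\hat\xi$, and each comes with its own $\mathcal I$.

The series of convolution powers converges for all bounded arguments, since
$$|g^{*j}(z)|\le(\sup|g|)^j\,\frac{z^{j-1}}{(j-1)!}. \tag{7.5}$$

**Lemma 7.3.** *Let $z_i=2^{i-1}\delta$. For every $i\ge0$, there are $r_i,C_i$ such that, if $R>r_i$, the equation $\hat{\mathcal R}=0$ has a solution on $[0,z_i]\times\mathcal D_{R-r_i}$. This solution is piecewise continuous in $z$, holomorphic in $\zeta$, and bounded by $C_i$ in $\mathcal X$.*

*Proof.* For $i=0$, take the Borel transform of the series in Lemma 7.2.

Suppose the claim holds for $i$, and extend the solution by zero to a function $\hat\xi^0$. We seek a solution $\hat\xi^0+\hat\xi^1$ on $[0,2z_i]$, with $\hat\xi^1=0$ on $[0,z_i]$. The convolution of two functions vanishing on $[0,z_i]$ vanishes on $[0,2z_i]$. The equation for $\hat\xi^1$ is therefore affine.

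By Lemma 4.1b), $L_z^{-1}$ is bounded on $[z_i,2z_i]$. Applying it gives
$$\hat\xi^1=\Phi+(\mathcal K_1+\mathcal K_2)\hat\xi^1,\qquad\Phi=-L_z^{-1}\hat{\mathcal R}(\hat\xi^0).$$
Here $\mathcal K_2$ collects the terms with two derivatives $D_j$ on $\hat\xi^1$, and $\mathcal K_1$ the others. By Cauchy's estimates and (7.5), $\Phi$ and all convolution kernels are bounded on $\mathcal D_{R-r_i-1}$.

Write $\|\cdot\|_{(r)}$ for the supremum norm on $\mathcal D_r$. The two features of $\mathcal V$ give, for some $C\ge1$,
$$\|\mathcal K_mg(z)\|_{(r-\epsilon)}\le C(1+\epsilon^{-1})^m\,\mathcal I^m\big[\|g\|_{(r)}\big](z),\qquad0<\epsilon<r\le R-r_i-1.$$
Consider a product $\mathcal K_{m_1}\cdots\mathcal K_{m_l}$ with $m_1+\dots+m_l=m$, and take $\epsilon=\varrho/m$ in each factor. The total loss of radius is at most $\varrho$, and the operator norm is at most
$$C^m\Big(1+\frac m\varrho\Big)^m\frac{(2z_i)^m}{m!}\le\Big(2eCz_i\Big(\frac1m+\frac1\varrho\Big)\Big)^m.$$
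There are at most $2^m$ such products. Hence the Neumann series converges for $\varrho=16eCz_i$, and we may take $r_{i+1}=r_i+1+\varrho$. ∎

*Proof of Proposition 7.1.* Choose $i$ with $z_i\ge Z$. Then take $R=r_i+2$, which is possible because $r_i$ does not depend on $R$. Choose $T_0$ accordingly, and define
$$\xi(N,\zeta)=\int_0^Ze^{-zN}\hat\xi(z,\zeta)\,dz.$$
The first two estimates follow from the bound on $\hat\xi$ and Cauchy's estimates. For large $N$, the residual $\mathcal R$ is the Laplace transform of $\hat{\mathcal R}(\mathbf 1_{[0,Z]}\hat\xi)$. This function vanishes for $z\le Z$, and it is $O(e^{Cz})$ by (7.5). Hence $\mathcal R=O(e^{-ZN})$. ∎

## 8 The scattering construction: Proof of Theorem 1.4

### 8.1 The solution in $\Omega$

Fix $Z>0$ by $Z^2=4p(2\|U\|_\infty)^{p-1}$, and define $\phi_{\rm app}$ by (7.1) and Proposition 7.1. For large $S_0$, this function is locally $C^{1,1}$ in $\Omega$, and it is $C^2$ away from the spacelike curves $S+s\in\pi\mathbb Z$. It satisfies (1.3).

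Let $\mathfrak m=Ae^{-ZS}$. By (6.6) and $\mathcal CS=0$, for large $S_0$,
$$\mathfrak m_{uv}=(Z^2+q)A^{p-1}\mathfrak m\ge\tfrac12Z^2A^{p-1}\mathfrak m,\qquad-\mathfrak m_u\asymp a\mathfrak m,\qquad-\mathfrak m_v\asymp b\mathfrak m.$$
Since $\Omega$ contains the future of each of its points, we may define $\mathcal Jg(u,v)=\int_u^\infty\int_v^\infty g$ there. As $\mathfrak m$ is positive and decreasing in both variables, $|g|\le A^{p-1}\mathfrak m$ implies
$$|\mathcal Jg|\le2Z^{-2}\mathfrak m,\qquad|\partial_u\mathcal Jg|\lesssim a\mathfrak m,\qquad|\partial_v\mathcal Jg|\lesssim b\mathfrak m. \tag{8.1}$$

Write $\mathfrak n(\phi)=|\phi|^{p-1}\phi$. The function $\phi=\phi_{\rm app}+\psi$ solves (1.1) if
$$\psi=-\mathcal J\big(A^p\mathcal R+\mathfrak n(\phi_{\rm app}+\psi)-\mathfrak n(\phi_{\rm app})\big). \tag{8.2}$$
We have $|A^p\mathcal R|\le C_1A^{p-1}\mathfrak m$, with $C_1$ independent of $S_0$. Consider continuous $\psi$ with $|\psi|\le4C_1Z^{-2}\mathfrak m$. For large $S_0$, we have $|\phi_{\rm app}|+|\psi|\le2\|U\|_\infty A$. On this range, $\mathfrak n$ has Lipschitz constant at most $\frac14Z^2A^{p-1}$.

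By (8.1), the right-hand side of (8.2) preserves this set and contracts $\sup|\psi|/\mathfrak m$ by the factor $\frac12$. We obtain a $C^1$ solution $\phi$ in $\Omega$. By (8.1), it satisfies (1.3).

### 8.2 Extension to a global solution

*Step 1): Fluxes through $\Sigma$.* Parametrise $\Sigma$ by $Y$. On $\Sigma$ we have $au\asymp bv\asymp1$, $|du|\lesssim u\,dY$ and $|dv|\lesssim v\,dY$. By (1.3), the flux densities with respect to $dY$ are
$$O(A^2a)\ \text{ for }\partial_u,\qquad O(A^2b)\ \text{ for }\partial_v,\qquad O(A^2)\ \text{ for }u\partial_u\text{ and }v\partial_v. \tag{8.3}$$
Now $A^2a=e^{-\frac{p+3}2(T-cY)}$ and $A^2b=e^{-\frac{p+3}2(T+cY)}$. The assumption $\omega_0>\omega_*$ means that $\tanh(\omega_0/2)>c$. By (6.5), all three quantities in (8.3) therefore decay exponentially as $|Y|\to\infty$.

*Step 2): The limiting argument.* Let $\Sigma_n$ consist of $\Sigma\cap\{|Y|\le n+1\}$, continued on both sides by half-lines of constant $t$. Let $\beta$ be a smooth cutoff equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Pose the Cauchy data of $\beta(|Y|-n)\phi$ on the curved part, and zero data on the half-lines.

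The resulting global solution $\phi_n$ is compactly supported in space. It agrees with $\phi$ in the future domain of dependence of $\Sigma\cap\{|Y|\le n\}$, and these domains exhaust $\Omega$. Since $|\partial_uY|\lesssim a$ and $|\partial_vY|\lesssim b$ on $\Sigma$, the bounds (8.3) hold for $\phi_n$ uniformly in $n$. In particular, the energies of the $\phi_n$ are bounded.

For the weight, take $X=\max(-u,0)\partial_u+\max(v,0)\partial_v$. In $t>0$ we have $\mathcal B_X=2(\mathbf 1_{v>0}-\mathbf 1_{u<0})F\ge0$. Hence
$$\int_0^\infty x\,\mathbb T_{00}[\phi_n](0,x)\,dx=\mathcal F_X[\{t=0\}]\le\mathcal F_X[\Sigma_n]\lesssim1.$$
The same argument applies to $x<0$, so $\mathcal E[\phi_n]\lesssim1$.

Along a subsequence, $\phi_n$ converges locally uniformly and the initial derivatives converge weakly. The limit satisfies d'Alembert's integral equation and extends $\phi$. By lower semicontinuity, it has $\mathcal E<\infty$.

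*Step 3): The complement of $\Omega$.* Let $P=(t,x)\notin\Omega$, with $t$ large and, say, $x\ge0$. Let $P'\in\Sigma$ have the same value of $v\ge t/2$.

Consider the null segment $PP'$ together with the half-line $\{t\}\times[x,\infty)$. Since $t$ increases along $\Sigma$ for $Y>0$, this curve lies to the past of the part of $\Sigma_n$ beyond $P'$, for large $n$. By (8.3) and (6.5), the fluxes of $\partial_u$ and $\partial_v$ through it are $O(A^2a)$ and $O(A^2b)$, evaluated at $P'$. These bounds pass to the limit $n\to\infty$.

Since $A^4ab=A^{p+3}$, inequality (3.2) on $PP'$ gives $|\phi(P)|\lesssim A(P')$. At $P'$ we have $Y\asymp\log v$, so $A^2a\lesssim v^{-\epsilon}$ and $A^{p+1}=A^2ab\lesssim v^{-1-\epsilon}$. This proves (1.4). ∎

## 9 Computation of the rates: Proof of Theorem 1.5

*Step 1): The potential energy.* The upper bound is Theorem 1.2. For large $t$, the interval $t/4\le x\le t/2$ lies in $\Omega$. On it, (6.3) gives $Y=O(1)$. Hence $\omega\to0$ and $a/b=(1+o(1))v/u$. By Lemma 6.1c),
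$$t\asymp\chi/a\asymp T^{-1/2}e^{(p+3)T/2},\qquad\text{so}\qquad A\asymp\big(t\sqrt{\log t}\big)^{-\frac2{p+3}}.$$
Moreover, $-\partial_xS=(a-b)/2\asymp A^{(p-1)/2}\gg1/t$. So $|U(S)|\ge\frac12\|U\|_\infty$ on a fixed proportion of the interval. By (1.3),
$$\int|\phi|^{p+1}dx\gtrsim t\big(t\sqrt{\log t}\big)^{-\frac{2(p+1)}{p+3}}=\Lambda(t).$$

*Step 2): The supremum.* By (1.4) and symmetry, it suffices to consider $\Omega\cap\{x\ge0\}$. There $-C\le Y\lesssim T$ and $t\asymp v\asymp\chi/b$, so $T\asymp\log t$. We have
$$tA^{p+1}\asymp A^2a\chi=\chi\,e^{-T(1+\cosh\omega_*)+Y\sinh\omega_*}.$$
Fix $\omega_1\in(\omega_*,\omega_0)$. For $Y\ge T\tanh\omega_1$, the right-hand side is exponentially small in $T$, by Lemma 6.1b) with $\omega'=\omega_1$. In the remaining range, Lemma 6.1c) gives
$$tA^{p+1}\asymp T^{-1/2}\exp\Big(-\sqrt{T^2-Y^2}\,\big(\cosh(\omega-\omega_*)-1\big)\Big).$$
This proves the upper bound.

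For the lower bound, note that every late time slice meets the ray $Y=T\tanh\omega_*$. Along this ray, $tA^{p+1}\asymp T^{-1/2}$, $b/a\to0$ and $S\to\infty$. Moving a distance $O(1/a)$ along the slice changes $\zeta$ by $O(1/S)$, while $S$ runs through a full period. So (1.3) gives $\|\phi(t)\|_{L^\infty}\gtrsim(t\sqrt{\log t})^{-1/(p+1)}$.

*Step 3): Injectivity.* Suppose that $f$ and $\tilde f$ give the same solution. Follow the spacetime points that, for $f$, correspond to a ray $Y=T\tanh\omega$ with $|\omega|<\omega_*$. By (1.3), the maxima of $|\phi|$, $|\phi_u|$ and $|\phi_v|$ over one oscillation determine $A$, $a$ and $b$ up to factors $1+o(1)$. Hence the two hodograph coordinates of these points differ by $o(1)$.

By (6.3) and Lemma 6.1a), it follows that $\tilde\chi/\chi\to1$ along the ray. Lemma 6.1c) then gives $\int(f-\tilde f)(y)e^{y\sinh\omega}dy=0$ for all $|\omega|<\omega_*$. Hence $f=\tilde f$. ∎
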